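\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}

\title{The complete list of (locally self-interacting) burglars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the continuous, recurrent, symmetric and self-similar real-valued processes that have a continuous local time and interact locally with it, in the sense that what they do in an interval depends only on their position and their local time in that interval. Up to a time change, they are the true self-repelling motion, the Brownian motions perturbed at their extrema, and the polynomially self-repelling motions, whose index is extended to $(-1/2,\infty)$. We deduce a uniqueness theorem for the true self-repelling motion: up to a constant factor, it is the only such process that solves the T\'oth--Werner equation, and the only one that is driven by the gradient of its local time. We also answer a question of Dumaz: the processes of this class whose position is uniform given their local time form a one-parameter family.
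\end{abstract}

\section{Introduction}

In \cite{TW}, B\'alint T\'oth and Wendelin Werner built a continuous process $(X_t,t\ge0)$ on the line that is pushed away from the places where it has spent the most time. This true self-repelling motion (TSRM) scales like $t^{2/3}$ and is not a semimartingale. It has nevertheless an occupation time density $\Lambda_t(x)$, the pair $(X_t,\Lambda_t)$ is Markov, and the walker only feels the part of the profile $\Lambda_t$ that is next to it.

Dumaz \cite{D} found that this walker is a clever burglar. Given $\Lambda_1$, the position $X_1$ is uniform on the excursion interval $I$ of $\Lambda_1$ that is furthest from the origin. She asked whether processes of another kind can hide as well. More broadly, Erschler, T\'oth and Werner \cite{ETW} asked whether other random local evolutions like the TSRM exist. In the present paper we start from the qualitative properties alone, and we find all the processes that have them.

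Let us call \emph{motion} a continuous process $X$ with $X_0=0$ that almost surely has a jointly continuous occupation time density $\Lambda_t(x)$, which tends to infinity with $t$ for all $x$. The \emph{trace} $X^J$ of $X$ on a compact interval $J$ is obtained by erasing the time spent outside $J$:
$$X^J\Big(\int_J\Lambda_t(x)\,dx\Big)=\pi_J(X_t),$$
where $\pi_J$ is the projection onto $J$. A \emph{local motion} is a motion with the following properties.
\begin{itemize}
\item \emph{Symmetry:} $X$ and $-X$ have the same law.
\item \emph{Scaling:} for some $\nu\in(0,1)$ and all $c>0$, $(X_{ct})$ and $(c^\nu X_t)$ have the same law.
\item \emph{Locality:} there are probability kernels $Q_J$, commuting with translations of the line, such that for each $J$ and almost every $t$, the conditional law of the trace of $X_{t+\cdot}$ on $J$ given $X[0,t]$ is $Q_J(\pi_J(X_t),\Lambda_t|_J)$.
\end{itemize}
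In plain words, somebody who only watches $J$ can predict what will happen there as well as somebody who watches the whole line. The discrete analogue holds for every walk whose jump probabilities depend on the numbers of crossings of the two adjacent edges. Nothing is assumed about the form or the regularity of the kernels.

In order to describe the answer, fix $\kappa\in(0,\infty]$ and $\delta<2$. A \emph{$(\kappa,\delta)$-system} is a finite family of squared Bessel processes in a common filtration,
$$dZ^i_y=\delta\,dy+2\sqrt{Z^i_y}\,dB^i_y,$$
that are absorbed at $0$, coalesce when they meet, and satisfy
$$d\br{B^i,B^j}_y=(Z^i_y/Z^j_y)^{\kappa}\,dy\qquad\hbox{while }0<Z^i_y<Z^j_y.$$
For $\kappa=\infty$ they are independent until they meet. Such a system exists and is unique in law, for any starting times and positions. Indeed, when $\kappa<\infty$ the correlation matrix is that of an Ornstein--Uhlenbeck process at the times $\log Z^i$. It is thus smooth and positive definite up to the first collision or absorption, after which one continues with fewer processes.

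Given a motion, $\nu\in(0,1)$ and $\sigma>0$, we put $\gamma=(1-\nu)/\nu$ and
$$Z_t(x)=(\Lambda_t(x)/\sigma)^{1/\gamma},\qquad T_{x,a}=\inf\{t:Z_t(x)>a\},\qquad F_{x,y}(a)=Z_{T_{x,a}}(y).$$
We call $y\mapsto F_{x,y}(a)$ the \emph{line} started from $(x,a)$. Within each half-line, it is \emph{outward} when $y$ moves away from the origin and \emph{inward} when $y$ moves towards it. The motion has \emph{type} $(\nu,\sigma,\kappa,\delta)$ if the outward lines of the two half-lines are independent, and if any finite family of outward lines of one half-line is a $(\kappa,\delta)$-system. Our main result is the following.

\begin{theorem}\label{main}
Every local motion has a type $(\nu,\sigma,\kappa,\delta)$, and
$$\delta=1\quad\hbox{or}\quad\kappa=1/2.$$
Conversely, let $\nu\in(0,1)$, $\sigma>0$, $\kappa\in(0,\infty]$ and $\delta<2$ satisfy this condition. Then there is a motion of type $(\nu,\sigma,\kappa,\delta)$, it is unique in law, and it is a local motion.
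\end{theorem}

Running $X$ with the clock $c\int_0^t\Lambda_s(X_s)^r ds$, $r>-1$, replaces $\Lambda$ by a multiple of $\Lambda^{r+1}$. This changes $\nu$ and $\sigma$ at will, and does not affect $\kappa$ and $\delta$. Up to these time changes, the list therefore consists of:
\begin{itemize}
\item the TSRM, which is by construction the motion of type $(\frac23,1,\infty,1)$;
\item the perturbed Brownian motions $X=B+\theta(\sup X+\inf X)$, $\theta<1$, of type $(\frac12,1,\frac12,2\theta)$ (see \cite{CPY,AHS1} for Ray--Knight theorems of this form);
\item the motions of type $(\frac12,\frac1{2\alpha+1},\alpha+\frac12,1)$ with $\alpha>-\frac12$ and $\alpha\neq0$.
\end{itemize}
For $\alpha>0$ the latter are the polynomially self-repelling motions, recently constructed by Yu \cite{Y2} and by Kosygina, Mar\^ech\'e, Mountford and Peterson \cite{KMMP}. The range $\alpha<0$ is not treated there.

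One can then recognize the TSRM without any reference to the Brownian web. Let $\tau$ be an independent exponential time. T\'oth and Werner proved that the TSRM solves $dX=-\nabla\Lambda\,dt$, in the sense that
\begin{equation}\label{TWeq}
\lambda\int_0^\tau\frac{\Lambda_s(X_s+\eps)-\Lambda_s(X_s-\eps)}{2\eps}\,ds\ \longrightarrow\ -X_\tau+\theta\Big(\sup_{[0,\tau]}X+\inf_{[0,\tau]}X\Big)
\end{equation}
in probability as $\eps\to0$, with $\lambda=1$ and $\theta=1/4$. They also proved that $\eps^{3/2}\mathcal N(\eps)$ converges in probability, where $\mathcal N(\eps)$ is the total number of crossings of the intervals $[k\eps,(k+1)\eps]$ before $\tau$.

There is a softer way to say that a motion is driven by the gradient. Let $T<T'$ be the times at which the local time at $1$ exceeds $h$ and $h+1$, and call $(\Lambda_{T'}-\Lambda_T)|_{[1,2]}$ the \emph{layer}. We say that $X$ \emph{feels the gradient} if there is a non-constant map $K$, from positive continuous functions to laws on $C[1,2]$, with the following properties. It is weakly continuous for the uniform norm, $K(f+c)=K(f)$ for $c>0$, and for all $h>0$ the conditional law of the layer given $f=\Lambda_T|_{[1,2]}$ is $K(f)$ on the event that $f$ is positive.

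\begin{theorem}\label{char}
For a local motion $X$, the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is a constant multiple of the TSRM;
\item[(ii)] \eqref{TWeq} holds for some $\lambda\ne0$ and some $\theta\in\R$;
\item[(iii)] $X$ feels the gradient;
\item[(iv)] $\nu=2/3$ and $X$ has no quadratic variation, i.e.\ $\eps^2\mathcal N(\eps)\to0$ in probability.
\end{enumerate}
\end{theorem}

Note that in (ii) and (iii), the exponent $2/3$ is part of the conclusion. On the other hand, Dumaz's property does not single out the TSRM:

\begin{theorem}\label{burglar}
For a local motion with $\delta=1$, the conditional density of $X_1$ given $\Lambda_1$ is proportional to $\Lambda_1(x)^{(2-3\nu)/(2-2\nu)}1_{x\in I}$. For a general local motion, the conditional law is uniform on an excursion interval of $\Lambda_1$ if and only if $\nu=2/3$ and $\delta=1$.
\end{theorem}

Up to a constant factor, there is thus exactly one clever burglar for each $\kappa\in(0,\infty]$. We will see that they all have the same law of $(X_t,\Lambda_t)$ at each fixed time, although for $\kappa<\infty$ their paths are at least as rough as Brownian paths.

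Powers of Bessel processes first appeared in this subject in T\'oth's Ray--Knight theorems \cite{T}. Kosygina, Mountford and Peterson \cite{KMP} showed that the law of one line does not identify a scaling limit, and \cite{KP,KMMP} showed that the joint law of the lines does. The closest general result is that of \cite{KMMP}. There the Bessel form of the lines, motivated by scaling, and their Markov property are assumptions, and their joint law is an input. Theorem \ref{main} determines which joint laws can occur. Our construction follows the plan of \cite{TW}, as does that of \cite{Y2}, and the duality of the polynomially self-repelling flows was proved in \cite{Y1}. The density in Theorem \ref{burglar} was found for the polynomially self-repelling motions by Yu \cite{Y3}.

A word is in order about the scope of these results. Locality is formulated in \cite{TW} for the process stopped when it leaves a neighborhood of its position. We use traces instead, and the fact that the TSRM is local in this stronger sense is part of Theorem \ref{main}. Some strengthening is needed: a random multiple of the TSRM has the weaker property, because the walker can read the factor from the quadratic variation of the profile. We do not treat the weaker notion, nor discontinuous profiles.

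The proof plays two Markov properties against each other. The horizontal one says that the lines form a stochastic flow in the sense of Harris \cite{H}, with an unknown correlation function. The vertical one says that a line separates what is above it from what is below it. This forces the correlation function to be multiplicative, as in Doob's theorem on Gaussian Markov processes \cite{Doob}. The constraint on $\delta$ arises because the walker must use the same rule on both sides of the origin.

\section{From the motion to its lines}\label{sec:nec}

\paragraph{Inverse local times.} The following facts hold for any motion. Since $\Lambda_t(x)$ only grows when $X_t=x$, we have $X(T_{x,a})=x$. For $x\ne y$, the map $F_{x,y}$ is a function of the trace on the interval between $x$ and $y$. This interval is crossed finitely many times in bounded time. Hence $F_{x,y}$ is a \emph{step map}: it is non-decreasing, right-continuous and unbounded, and it takes finitely many values on bounded sets. As $F_{x,y}(a)>b$ means that $T_{y,b}<T_{x,a}$, we have
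\begin{equation}\label{inv}
F_{x,y}(a)>b\iff F_{y,x}(b)\le a
\end{equation}
and, with the convention $F_{y,z}(0-)=0$,
\begin{equation}\label{sand}
F_{y,z}(b-)\le F_{x,z}(a)\le F_{y,z}(b)\qquad\hbox{for }b=F_{x,y}(a).
\end{equation}
Finally, with $m(da)=\sigma\gamma a^{\gamma-1}da$, the occupation time formula gives
\begin{equation}\label{cov}
\int_0^\infty g(t)\,dt=\int_\R\int_0^\infty g(T_{x,a})\,m(da)\,dx.
\end{equation}

\paragraph{Independence of the traces.} In the rest of this section, $X$ is a local motion.

\begin{lemma}\label{indep}
The traces of $X$ on intervals with disjoint interiors are independent. The law of $X^{[x,x+\ell]}-x$ is the same for all $x\ge0$.
\end{lemma}

\begin{proof}
Take disjoint intervals $J_1,\dots,J_n$ and bounded functionals $\Phi_i$ of $X^{J_i}$. Let $M^i$ be the c\`adl\`ag martingale of conditional expectations of $\Phi_i$ given the past of $X$. Both $\pi_{J_i}(X_t)$ and $\Lambda_t|_{J_i}$ can be read from the part of $X^{J_i}$ drawn before time $t$. By locality, for almost every $t$, the conditional expectation is therefore a fixed function of that part of the trace. So $M^i$ is constant on the time intervals during which $X$ avoids $J_i$. Moreover, if $0\notin J_i$, then $M^i_0$ is the mean of $\Phi_i$ under $Q_{J_i}(\pi_{J_i}(0),0)$.

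Each time has a neighborhood in which at most one of the $M^i$ moves, so that their product is a martingale. At most one of the $M_0^i$ is random. Hence $\EE\prod\Phi_i=\prod\EE\Phi_i$. The expression of $M^i_0$ gives the second statement for $x>0$. The remaining cases follow because $X^J$ depends continuously on the endpoints of $J$.
\end{proof}

\paragraph{One line.} Let $\mathcal G_y$ be the $\sigma$-field generated by $X^{[0,y]}$. The next two lemmas only use symmetry, scaling and the conclusion of Lemma \ref{indep}.

\begin{lemma}\label{one}
For a suitable $\sigma$ and some $\delta<2$, the outward lines are squared Bessel processes of dimension $\delta$ absorbed at $0$, and the inward lines are squared Bessel processes of dimension $2-\delta$ reflected at $0$. For fixed $y$ between $x$ and $z$, almost surely,
\begin{equation}\label{flow}
F_{x,z}=F_{y,z}\circ F_{x,y}.
\end{equation}
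Finite families of outward lines, or of inward lines, are coalescing strong Markov processes in the filtration of the traces on the intervals that they have crossed.
\end{lemma}

\begin{proof}
We work on the positive half-line. The set of $b>0$ at which $a\mapsto T_{0,a}$ jumps with positive probability is countable and invariant under dilations. It is therefore empty, and outward maps have no fixed discontinuity in $(0,\infty)$.

Let us show that $F_{0,y}(0)=0$. Let $S_y$ be the hitting time of $y$. The events $\{\Lambda_{S_y}(0)>0\}\in\mathcal G_y$ increase with $y$, and by scaling they all have the same probability. Their intersection is independent of $X^{[\eps,1]}$ for all $\eps>0$, hence of $X^{[0,1]}$, so this probability is $0$ or $1$. If it were $0$, Lemma \ref{indep} would give $\Lambda_{S_1}(x)=0$ a.s.\ for each $x\in(0,1)$, and $X$ would cross $(0,1)$ in no time. Thus $T_{0,0}<S_y$, which proves the claim.

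By \eqref{sand} and independence, \eqref{flow} now holds for outward maps, first at rational points and then everywhere by right-continuity. So the outward lines are jointly Markov and homogeneous in $y$. As $F_{0,y}$ is a.s.\ continuous at each fixed point, their semigroup preserves bounded continuous functions. They are thus strong Markov, they coalesce, and they are absorbed at $0$.

Lamperti's theorem \cite{L} states that a continuous strong Markov process on $(0,\infty)$, absorbed at $0$ and invariant under $Z\mapsto cZ_{\cdot/c}$, solves $dZ=\mu\,dy+s\sqrt Z\,dB$ for some constants $\mu$ and $s\ge 0$. This applies to our line. If $s=0$, then $F_{0,y}(a)=(a+\mu y)^+$ is not a step map. So $s>0$, and we choose $\sigma$ so that $s=2$. The dimension $\delta$ is smaller than $2$ because profiles have compact support.

By \eqref{inv}, inward maps are positive. They have no fixed discontinuity in $(0,\infty)$, because the outward lines have no atoms there. This gives \eqref{flow}, the strong Markov property and coalescence for inward lines, and then \eqref{flow} in general by composing at the origin. Finally, $\PP(F_{y,0}(b)\le a)=\PP(F_{0,y}(a)>b)$. This is the classical duality relation between the reflected process of dimension $2-\delta$ and the absorbed process of dimension $\delta$ (see \cite{CR,AHS2}), and it identifies the inward semigroup.
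\end{proof}

\paragraph{Two lines.} Consider two outward lines, or two inward lines, $Z$ and $Z'$. We start them from the same abscissa with $0<Z_0<Z'_0$ and index them by the distance to that abscissa. Let $B,B'$ be their driving Brownian motions, let $U=\log(Z'/Z)$, and let $\zeta$ be the first time at which $Z=0$ or $Z=Z'$. By scaling,
$$\rho(u):=\limsup_{\eps\to0}\eps^{-1}\,\EE\br{B,B'}_{\eps\wedge\zeta}\in[-1,1]$$
depends only on $u=U_0$.

\begin{lemma}\label{two}
Before $\zeta$, we have $d\br{B,B'}=\rho(U)\,dy$, and $U$ spends no time in any given Lebesgue null set. If $u$ is a Lebesgue point of $\rho$, then
\begin{equation}\label{leb}
\EE\int_0^{\eps\wedge\zeta}|\rho(U_y)-\rho(u)|\,dy=o(\eps).
\end{equation}
\end{lemma}

\begin{proof}
The process $C_y=\br{B,B'}_{y\wedge\zeta}$ is $1$-Lipschitz. For almost every $y$, it is a.s.\ differentiable at $y$. Being a left derivative, $C'_y$ is determined by the past, so it is the limit of the conditional expectations of $(C_{y+\eps}-C_y)/\eps$. On $\{y<\zeta\}$, this limit is $\rho(U_y)$ by the Markov property.

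Next, $d\br U/dy\ge4(Z^{-1/2}-Z'^{-1/2})^2>0$, and the occupation time formula gives the second statement. To prove \eqref{leb}, we may stop $(Z,Z')$ when it leaves a small neighborhood of its starting point. Then $U$ has a bounded drift, and $d\br U/dy$ is bounded above and below. By Tanaka's formula, the mean local times of $U$ at time $\eps$ are $O(\sqrt\eps)$ uniformly in the level. The times at which $|U-u|\le k\sqrt\eps$ therefore contribute at most
$$O(\sqrt\eps)\int_{|v-u|\le k\sqrt\eps}|\rho(v)-\rho(u)|\,dv=o(\eps).$$
The other times contribute $O(\eps/k^2)$, and $k$ is arbitrary.
\end{proof}

\paragraph{Three lines.} We now use locality in the vertical direction.

\begin{lemma}\label{vert}
Let $x\in\{-2,1\}$ and $J=[x,x+1]$. For almost every $b>0$, given the trace on $J$ before $T=T_{x,b}$, the trace on $J$ after $T$ has law $Q_J(x,\Lambda_T|_J)$.
\end{lemma}

\begin{proof}
By \eqref{cov}, the locality property holds at the time $T_{w,a}$ for almost every $(w,a)$. Fix such a pair with $x-1<w<x$ and $a>0$. The variable $b=F_{w,x}(a)$ is independent of $X^J$, and it has a positive density on $(0,\infty)$ by Lemma \ref{one}. By \eqref{flow}, the profiles at times $T_{w,a}$ and $T_{x,b}$ agree on $J$, so that these two times cut $X^J$ at the same place. It remains to condition on $b$.
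\end{proof}

We fix one value of $b$ for which this holds for both intervals.

\begin{propo}\label{three}
For outward lines, there is $\kappa\in(0,\infty]$ such that $\rho(u)=e^{-\kappa u}$ almost everywhere.
\end{propo}

\begin{proof}
Take $u,v>0$ such that $u$, $v$ and $u+v$ are Lebesgue points of $\rho$. Let $Z^1,Z^2,Z^3$ be the lines on $[1,2]$ started at $1$ from the heights $be^{-u}$, $b$ and $be^v$. The first two are functions of the trace before $T_{1,b}$, and the third is a function of $Z^2$ and of the trace after $T_{1,b}$. By Lemma \ref{vert}, $Z^1$ and $Z^3$ are independent given $Z^2$.

Write $\rho_{ij}=\rho(|\log(Z^i/Z^j)|)$. For $i=1,3$, let $\zeta_i$ be the time $\zeta$ of the pair $\{Z^i,Z^2\}$, and put
$$N^i_y=\int_0^{y\wedge\zeta_i}(dB^i-\rho_{i2}\,dB^2).$$
This martingale is a functional of $(Z^i,Z^2)$, and it is orthogonal to $B^2$. Since $Z^2$ is a strong solution driven by $B^2$, each of its square-integrable functionals is a constant plus a stochastic integral with respect to $B^2$. Hence $\EE(N^i_\eps\,|\,Z^2)=0$, and conditional independence gives
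$$0=\EE(N^1_\eps N^3_\eps)=\EE\int_0^{\eps\wedge\zeta_1\wedge\zeta_3}(\rho_{13}-\rho_{12}\rho_{23})\,dy.$$
Dividing by $\eps$ and using \eqref{leb}, we get $\rho(u+v)=\rho(u)\rho(v)$ for almost every $(u,v)$.

If $\rho=0$ almost everywhere, we take $\kappa=\infty$. Otherwise, integrating in $v$ over an interval on which $\int\rho\ne0$ shows that $\rho$ has a continuous version. This version is multiplicative and bounded, so it is $e^{-\kappa u}$ with $\kappa\ge0$. If $\kappa=0$, two lines have the same driving Brownian motion. Then $Z'-Z$ is a stochastic exponential, and it does not vanish as long as $Z>0$. This is impossible because $F_{0,1}$ is a step map.
\end{proof}

So $X$ has type $(\nu,\sigma,\kappa,\delta)$.

\paragraph{The two sides of the origin.} The next statement completes the proof of the first half of Theorem \ref{main}.

\begin{propo}
Either $\delta=1$ or $\kappa=1/2$.
\end{propo}

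\begin{proof}
Let $\PP$ and $\PP^*$ be the laws of the pair $(Z,Z')$ of lines going to the right from the heights $b$ and $2b$, over $[1,2]$ and over $[-2,-1]$ respectively. We index both pairs by $[0,1]$. Under $\PP^*$ the lines are inward, so that both have dimension $\delta^*=2-\delta$. By Lemma \ref{vert}, the conditional law of $Z'$ given $Z$ is given by the same kernel under $\PP$ and $\PP^*$. On the event $\mathcal E$ that $Z$ stays positive, we therefore have $\PP^*=D_1\cdot\PP$, where $D$ is the stochastic exponential of $\int(\delta^*-\delta)\,dB/(2\sqrt Z)$.

Let $\eta\le1$ be the exit time of $(Z,Z')$ from a small neighborhood of $(b,2b)$. Let $k>0$ be the probability that a process of dimension $\delta^*$ started from $Z_\eta$ stays positive during the time $1-\eta$. For an event $A$ prior to $\eta$, the strong Markov property gives
$$\EE^*(1_A\,k)=\PP^*(A\cap\mathcal E)=\EE(1_{A\cap\mathcal E}D_1)=\EE(1_A\,D_\eta\,k).$$
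Hence $\PP^*=D_\eta\cdot\PP$ up to time $\eta$. By Girsanov's theorem, the drift of $Z'$ under $\PP^*$ before $\eta$ is
$$\delta+(\delta^*-\delta)(Z/Z')^{\kappa-1/2}.$$
This drift is also equal to $\delta^*$. As $Z<Z'$, we get $\delta^*=\delta$ or $\kappa=1/2$.
\end{proof}

\section{From the lines to the motion}\label{sec:ex}

We now fix parameters as in the second half of Theorem \ref{main}.

\begin{lemma}\label{coal}
Let $Z\le Z'$ be a $(\kappa,\delta)$-system started from $0\le a<a'$, and let $p=\min(1,1-\delta/2)$. Then
$$\PP\Big(Z_y\ne Z'_y,\ \sup_{[0,y]}Z'<M\Big)\le C_M\,(a'^p-a^p)/y.$$
\end{lemma}

\begin{proof}
The process $D=Z'^p-Z^p$ is a non-negative supermartingale. As long as $Z<Z'<M$,
$$d\br D/dy\ge4p^2Z'^{\,2p-1}\big(1-(Z/Z')^{2\kappa}\big)\ge c\,Z'^{\,p-1}D\ge c_MD.$$
By It\^o's formula, $1-\exp\big(-D_s/(\eps+c_M(y-s)/2)\big)$ is a supermartingale for $s\le y$, until $Z'$ reaches $M$. Take expectations and let $\eps\to0$.
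\end{proof}

\paragraph{Uniqueness.} The type determines the joint law of the outward maps. These determine the inward maps by \eqref{inv}. By \eqref{sand}, Lemma \ref{coal} and the independence of the two sides, the maps across the origin are obtained by composing at $0$. Now
\begin{equation}\label{rec}
T_{x,a}=\sigma\int F_{x,y}(a)^\gamma\,dy\qquad\hbox{and}\qquad X(T_{x,a})=x,
\end{equation}
and these times are dense when $(x,a)$ ranges over a countable dense set. So the type determines the law of $X$. In the same way, $X^J$ is a function of the maps between points of $J$.

\paragraph{Construction.} Run a $(\kappa,\delta)$-system from all rational heights at once. Summing Lemma \ref{coal} over subdivisions of $[0,A]$ shows that the values at time $y>0$ define a step map, which vanishes near $0$ and has no fixed discontinuity. By the Markov property, the laws of these maps form a semigroup under composition. Kolmogorov's extension theorem then provides outward maps $F_{x,y}$ between the dyadic points of each half-line. They satisfy \eqref{flow}, and they are independent on intervals with disjoint interiors. We define the inward maps by \eqref{inv}, and the maps across the origin by composing at $0$.

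The values of an inward map are the jump points of an outward map, so an inward map a.s.\ omits any fixed value. For $x<y<z$, the maps $F_{x,y}$ and $F_{z,y}$ are independent and one of them is inward. Hence \emph{their ranges are almost surely disjoint}. With \eqref{inv}, this gives
\begin{equation}\label{order}
F_{y,z}(F_{x,y}(a))>c\iff F_{x,y}(a)>F_{z,y}(c)\iff a\ge F_{y,x}(F_{z,y}(c)).
\end{equation}
Using this on each half-line and then with $y=0$, we see that \eqref{inv} and \eqref{flow} hold for all dyadic points, and therefore so does \eqref{order}.

Consider the curves $f_{x,a}=F_{x,\cdot}(a)$, defined on the dyadic numbers, for dyadic $x$ and $a\ge0$. By \eqref{order}, $f_{x,a}-f_{z,c}$ does not change sign on $[x,z]$. Since the maps are monotone, it does not change sign at all. So the curves are totally ordered. Each of them lies below some $f_{0,c}$, which is bounded and has compact support. Also, $f_{0,0}=0$, and $f_{0,c}\to\infty$ locally uniformly as $c\to\infty$.

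For $a\le A$, the probability that $|F_{0,\eps}(a)-a|>\eps^{1/3}$ decays faster than any power of $\eps=2^{-n}$. We apply this to the multiples $a$ of $\eps^{1/3}$, and use monotonicity and the Borel--Cantelli lemma. Almost surely, for large $n$, all outward maps between neighbors of $\eps\Z\cap[-A,A]$ are within $2\eps^{1/3}$ of the identity on $[0,A-1]$. As the curves do not cross, the same bound holds for the increments, between such neighbors, of every curve bounded by $A-2$. By chaining, the curves below $f_{0,c}$ extend to an equicontinuous family on $\R$.

The closure of this family is compact and totally ordered, and the area $\sigma\int f^\gamma$ is continuous and strictly increasing on it. The set of areas has no gap, because if $f(x)<a<g(x)$ then $f_{x,a}$ lies strictly between $f$ and $g$. So for each $t\ge0$ there is exactly one function $Z_t$ of area $t$ in these closures. The function $\Lambda_t(x)=\sigma Z_t(x)^\gamma$ is jointly continuous and increases to infinity with $t$. By right-continuity in $a$, the area of $f_{x,a}$ is $T_{x,a}=\inf\{t:Z_t(x)>a\}$.

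We put $X(T_{x,a})=x$. Let us check that this function is uniformly continuous on bounded sets. If $z-x>4\eps$, choose $x\le y_1<y_2<y_3\le z$ in $\eps\Z$. Then $f_{x,a}(y_2)$ and $f_{z,c}(y_2)$ belong to the ranges of $F_{y_1,y_2}$ and $F_{y_3,y_2}$, which are disjoint and locally finite. In a bounded time interval, only finitely many triples occur. So $|f_{x,a}(y_2)-f_{z,c}(y_2)|$ is bounded from below, and by continuity of $Z$ so is $|T_{x,a}-T_{z,c}|$.

Thus $X$ extends to a continuous path started at $0$. If $\Lambda(x)$ grows during $(s,t)$ for a dyadic $x$, then $X$ visits $x$ during $(s,t)$. So $\Lambda_t-\Lambda_s$ has mass $t-s$ and is carried by $X[s,t]$. Summing over fine subdivisions of time shows that $\Lambda$ is the occupation time density of $X$.

We have obtained a motion. Its trace on a dyadic interval is a function of the maps inside that interval, so the conclusion of Lemma \ref{indep} holds. With \eqref{sand} and Lemma \ref{coal}, this extends \eqref{flow} to outward maps between arbitrary points, and $X$ has the required type. Symmetry and scaling follow from uniqueness. In particular, Lemmas \ref{one} and \ref{two} apply to $X$.

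\paragraph{Inward lines.} Let us check that two inward lines have the same correlation $(Z/Z')^\kappa$ as two outward lines. For $0<b<b'$, \eqref{inv} gives
\begin{align*}
&\PP\big(F_{\eps,0}(b)\le b+s\sqrt\eps,\ F_{\eps,0}(b')\le b'+s'\sqrt\eps\big)\\
&\qquad=\PP\big(F_{0,\eps}(b+s\sqrt\eps)>b,\ F_{0,\eps}(b'+s'\sqrt\eps)>b'\big).
\end{align*}
The coefficients of the outward pair are continuous near $(b,b')$. So the two inward increments, divided by $\sqrt\eps$, converge in law to a Gaussian vector with correlation $(b/b')^\kappa$. Their fourth moments are bounded, and in $L^2$ they are close to $2\sqrt{b/\eps}\,B_\eps$ and $2\sqrt{b'/\eps}\,B'_\eps$. Hence the function $\rho$ of the inward lines is $e^{-\kappa u}$, and Lemma \ref{two} gives the claim.

\paragraph{Stacking the lines.} This is where we use the assumption that $\delta=1$ or $\kappa=1/2$.

\begin{lemma}\label{stack}
Let $[x,z]$ be any interval, let $0\le a_1<\dots<a_n$, and let $Z^i=F_{x,\cdot}(a_i)$ on $[x,z]$. The conditional law of $Z^{i+1}$ given $Z^1,\dots,Z^i$ depends only on $Z^i$ and $a_{i+1}$, through a kernel that commutes with translations of $[x,z]$.
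\end{lemma}

\begin{proof}
If $\kappa=\infty$, then $\delta=1$. On both sides of the origin, $\sqrt{Z^{i+1}}$ is a Brownian motion until it meets $\sqrt{Z^i}$. These Brownian motions and the one that drives $Z^1$ are orthogonal, so they can be extended to independent ones, and the lemma follows.

Suppose that $\kappa<\infty$. Put $q=\kappa+1/2$ and $\beta(z)=q(\delta+2\kappa-1)z^{q-1}1_{z>0}$. On the positive half-line, It\^o's formula gives
$$d(Z^i)^q=2q(Z^i)^\kappa dB^i+\beta(Z^i)\,dy.$$
If $\delta=1$, the same holds on the negative half-line. There is no local time term, because $r\mapsto|r|^{2q}$ has an absolutely continuous derivative. If $\kappa=1/2$, the drift on the negative half-line is $2-\delta$ instead of $\delta$, but this cancels in the difference of two lines. In all cases,
$$d\br{(Z^i)^q,(Z^j)^q}=4q^2\min(Z^i,Z^j)^{2\kappa}dy.$$
So $(Z^1)^q$ and the differences $V^i=(Z^{i+1})^q-(Z^i)^q$ have mutually orthogonal martingale parts. On an enlarged space, there are therefore independent Brownian motions $W^0,\dots,W^{n-1}$ such that $W^0$ drives $Z^1$ and such that, with $f=Z^i$, the process $V=V^i$ solves
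\begin{equation}\label{sde}
dV=2q\big((f^q+V)^{2\kappa/q}-f^{2\kappa}\big)^{1/2}dW^i+\big(\beta((f^q+V)^{1/q})-\beta(f)\big)\,dy
\end{equation}
until it is absorbed at $0$. The coefficients are locally Lipschitz in $V>0$, and $\beta(f)$ is integrable, so the solution is strong. By induction, $Z^i$ is a function of $W^0,\dots,W^{i-1}$. The required kernel is thus given by the law of the solution of \eqref{sde}, an equation in which the position of the origin does not appear.
\end{proof}

\paragraph{Locality.} Fix $J$ and $(w,a)$, and put $T=T_{w,a}$ and $f=Z_T$. Cut the line into cells by a locally finite set that contains $w$ and the endpoints of $J$. For a cell with endpoints $x$ and $y$, where $x$ is the closer to $w$, we call \emph{lower map} and \emph{upper map} the restrictions of $F_{x,y}$ to $[0,f(x)]$ and to $(f(x),\infty)$.

Let us explore the cells one by one, going away from $w$. The trace on a new cell is independent of the previous ones, which determine the entrance height $f(x)$. Lemma \ref{stack} and its mirror image then show the following. Given $f$ and all the lower maps, the upper maps are independent, and the law of each of them depends only on the restriction of $f$ to its cell. By \eqref{flow}, the upper maps are functions of $f$ and of the upper maps of any finer subdivision. The statement therefore remains true if we also condition on the lower maps of a sequence of finer subdivisions with mesh tending to $0$.

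By \eqref{inv}, \eqref{flow} and \eqref{rec}, applied to the points below $f$, these lower maps determine $X[0,T]$. Applied to the points above $f$, the same formulas express the trace of $X_{T+\cdot}$ on $J$ in terms of $\pi_J(w)$, of $f|_J$ and of the upper maps of the cells inside $J$. The conditional law of this trace given $X[0,T]$ is thus a measurable function of $\pi_J(w)$ and $f|_J$, which commutes with translations. This holds for all $(w,a)$, so by \eqref{cov} it holds at almost every deterministic time. The proof of Theorem \ref{main} is complete.

\section{How to recognize the true self-repelling motion}

We now prove Theorem \ref{char}. Multiplying $X$ by a constant only changes $\sigma$. So by Theorem \ref{main}, (i) means that $\nu=2/3$ and $\kappa=\infty$. The results of \cite{TW} recalled in the introduction show that (i) implies (ii) and (iv).

\paragraph{The gradient.} By Lemma \ref{stack}, the layer of the TSRM is $1+W_{y-1}-f(y)+f(1)$, stopped at $0$, where $W$ is a Brownian motion. By the Cameron--Martin theorem, the minimum of the unstopped path over a fixed interval $[1,y]$ is a.s.\ not $0$. So the path crosses $0$ as soon as it hits it, and the law of the layer is continuous in $f$. This proves that (i) implies (iii).

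Conversely, assume (iii). For almost every $f$, $K(f)$ is given by Lemma \ref{stack}. The constant function $h$ is in the support of the law of $f$. As $f$ tends to it, the coefficients of \eqref{sde} converge locally uniformly in $V>0$. So under $K(h)$, until it first vanishes, the layer is described by \eqref{sde} with a constant lower line, or by a Brownian motion $\sqrt{Z}$ if $\kappa=\infty$. In both cases, the initial slope of its quadratic variation is
$$4\gamma^2\sigma^{1/\gamma}(h+1)^{2-1/\gamma}\Big(1-\Big(\frac h{h+1}\Big)^{2\kappa/\gamma}\Big).$$
This cannot depend on $h$. If $\kappa<\infty$, comparing $h\to0$ with $h\to\infty$ gives $\gamma=1$ and $\kappa=1/2$. But then \eqref{sde} does not involve the positive function $f$, and $K$ is constant, which is excluded. So $\kappa=\infty$, and then $\gamma=1/2$, which is (i).

\paragraph{The crossings.} Suppose that $\kappa<\infty$, with $\nu$ arbitrary. Consider two outward lines started from $1\le a<a'\le2$. Until one of them leaves $[1/2,3]$, their difference $D$ is a martingale with $d\br D\le CD\,dy$. In order to vanish, it must leave the interval $(0,2(a'-a))$. The exponential martingale inequality gives
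$$\PP(F_{0,\eps}(a)=F_{0,\eps}(a'))\le2e^{-c(a'-a)/\eps}+O(\eps).$$
So the set of $(a,a')\in[1,2]^2$ with $F_{0,\eps}(a)=F_{0,\eps}(a')$ has mean area $O(\eps)$. Let $n_k$ be the number of values of $F_{k\eps,(k+1)\eps}$ on $[1,2]$. By the Cauchy--Schwarz inequality this area is at least $1/n_0$, so that $\PP(n_0\ge c/\eps)\ge1/2$.

The $n_k$, $k\ge 0$, are i.i.d., and each jump of a map corresponds to a crossing. On the event that $Z_\tau>2$ on $[0,1]$, we have $\mathcal N(\eps)\ge\sum_{k+1\le1/\eps}(n_k-1)$. This sum is at least $c'/\eps^2$ with probability tending to one. Hence (iv) implies (i).

\paragraph{The equation.} Assume (ii). Then \eqref{TWeq}, with $t$ in place of $\tau$, holds locally in $dt\otimes\PP$-measure. Under scaling, the limit of the left-hand side behaves like $t^{2-2\nu}$ and the right-hand side like $t^\nu$. The right-hand side is not identically zero, since $X$ moves while it is inside its past range. So $\nu=2/3$. We may take $\sigma=1$, so that $\Lambda=\sqrt Z$.

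Suppose that $\kappa<\infty$. The right-hand side of \eqref{TWeq} is a function of the position and of the profile. We will show that the left-hand side keeps a memory of the lines below the profile.

By \eqref{cov}, we can fix $w>0$, $a>0$ and a sequence $\eps\to0$ along which \eqref{TWeq} holds almost surely at the time $T=T_{w,a}$. Put $R=\Lambda_T$ and
$$G_y(h)=\sqrt{F_{y,y+\eps}(h^2)},\qquad A_y=\int_0^{R_y}(G_y(h)-h)\,dh.$$
By the occupation time formula, the integral in \eqref{TWeq} is
$$\frac1{2\eps}\int dy\int_0^T\big(\Lambda_s(y+\eps)\,d\Lambda_s(y)-\Lambda_s(y)\,d\Lambda_s(y+\eps)\big).$$
After an integration by parts, this is $\eps^{-1}\int A_y\,dy$ plus a function of $R$.

Let $J=[w,w+1]$, and let $\mathcal H$ be generated by $R|_J$ and by the traces outside $J$. Then $R$ is $\mathcal H$-measurable, and so is $A_y$ for $y\notin(w-\eps,w+1)$. By uniform continuity of $\Lambda$, $\sup_y|A_y|\to0$, so that intervals of length $\eps$ do not contribute to the limit. For $y\ge w$, $\EE(A_y\,|\,\mathcal G_y)$ is a function of $R_y$. We put
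$$\xi_y=A_y-\EE(A_y\,|\,\mathcal G_y)=\int_0^{R_y}(G_y(h)-\EE G_y(h))\,dh,\qquad M_\eps=\frac1\eps\int_w^{w+1-\eps}\xi_y\,dy.$$
Then \eqref{TWeq} implies that $M_\eps-Y_\eps\to0$ for some $\mathcal H$-measurable variables $Y_\eps$.

The variance of $G_y(h)$ is at most $C\eps$, uniformly in $h$. Indeed, by scaling we may take $\eps=1$, and for $h\ge1$ we use $|\sqrt Z-h|\le|Z-h^2|/h$. Moreover, $\xi_y$ and $\xi_{y'}$ are orthogonal if $|y-y'|>\eps$. So $M_\eps$ is bounded in $L^2$. If $M'_\eps$ is a conditionally independent copy given $\mathcal H$, then $M_\eps-M'_\eps\to0$ in probability, and hence weakly in $L^2$. It follows that
\begin{equation}\label{orth}
\EE(M_\eps N)\to0\qquad\hbox{for all $N\in L^2$ with }\EE(N\,|\,\mathcal H)=0.
\end{equation}

Let $R^1=\sqrt{F_{w,\cdot}(a/4)}$, and let $B^1$ and $B$ drive $R^1$ and $R$. Let $\eta\le w+1/2$ be the exit time of $(R^1,R)$ from a small neighborhood of its starting point. Write $k(h,h')=(\min(h,h')/\max(h,h'))^{2\kappa}$, and take $N=N_{w+1}$, where
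$$N_y=\int_w^{y\wedge\eta}\big(dB^1-k(R^1,R)\,dB\big).$$
As in the proof of Proposition \ref{three}, $\EE(N\,|\,\mathcal H)=0$. On the other hand, $\EE(\xi_yN)=\EE(\xi_y(N_{y+\eps}-N_y))$. Given $\mathcal G_y$, the covariance of $G_y(h)$ with $N_{y+\eps}-N_y$ is bounded by $C\eps$, and its first order in $\eps$ is given by the brackets of the lines. By dominated convergence,
$$\EE(M_\eps N)\to\EE\int_w^\eta dy\int_0^{R_y}\big(k(h,R^1_y)-k(h,R_y)\,k(R^1_y,R_y)\big)\,dh.$$
The integrand equals $k(h,R^1_y)\big(1-(\max(h,R^1_y)/R_y)^{4\kappa}\big)>0$. This contradicts \eqref{orth}. So $\kappa=\infty$, and Theorem \ref{char} is proved.

\section{Which burglars are clever}

\begin{proof}[Proof of Theorem \ref{burglar}]
Let $\mu_x=\int m(da)\,\PP(Z_{T_{x,a}}\in\cdot)$. By \eqref{cov},
\begin{equation}\label{green}
\int_0^\infty\PP(X_t\in dx,\ Z_t\in df)\,dt=dx\,\mu_x(df).
\end{equation}
The time $t$ is a function of the profile. So the conditional law of $x$ given $f$ under this measure is that of $X_t$ given $Z_t$ for almost every $t$, and then for all $t$ by scaling.

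Suppose that $\delta=1$. By Lemma \ref{one}, $\sqrt{Z_{T_{x,a}}}$ is a two-sided Brownian motion started from $\sqrt a$ at $x$, reflected between $x$ and $0$ and absorbed elsewhere. This law does not depend on $\nu$, $\sigma$ or $\kappa$. Only $m$ does, so that \eqref{green} is equal to the corresponding measure for the TSRM, multiplied by $2\sigma\gamma f(x)^{\gamma-1/2}$. For the TSRM, the conditional law of $x$ is uniform on $I$ by Dumaz's theorem \cite{D}. In general, its density on $I$ is therefore proportional to $\Lambda(x)^{1-1/(2\gamma)}$, and $1-1/(2\gamma)=(2-3\nu)/(2-2\nu)$. When $\nu=2/3$ and $\sigma=1$, the two measures are equal, so that $(X_t,\Lambda_t)$ has the same law as for the TSRM.

Conversely, suppose that the conditional law is uniform on an excursion interval. Then for almost all $0<x<x'$, the measures $\mu_x$ and $\mu_{x'}$ agree on the set of profiles that are positive on $[x,x']$. Looking at $(f(x),f(x'))$, we get
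$$m(da)\,P_y(a,db)=m(db)\,P^*_y(b,da)$$
for almost every $y>0$. Here $P$ and $P^*$ are the squared Bessel semigroups of dimensions $\delta$ and $2-\delta$, killed at $0$. Letting $y\to0$, we see that their generators are adjoint in $L^2(m)$ on smooth functions with compact support in $(0,\infty)$. The adjoint of $2z\partial^2+\delta\partial$ is
$$2z\partial^2+(4\gamma-\delta)\partial+(\gamma-1)(2\gamma-\delta)/z.$$
It is equal to $2z\partial^2+(2-\delta)\partial$ only if $\gamma=1/2$ and $\delta=1$, that is, only if $\nu=2/3$ and $\delta=1$.
\end{proof}

\end{document}
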